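\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathscr{H}}
\newcommand{\Pa}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title[On regularity of mean curvature flow with obstacles]
{On regularity of Brakke's mean curvature flow\\ with obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean curvature flow, obstacle problem, partial regularity}

\begin{document}
\begin{abstract}
We study the mean curvature flow with $C^{1,1}$ obstacles in any dimension $d\ge2$.
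For almost every parallel displacement of the initial surface and the obstacles,
we prove that the solution is $C^{1,1}$ outside a closed set of locally finite
$(d-1)$-dimensional parabolic Hausdorff measure. This bound is sharp.
Up to a null set, the singularities are collisions of two sheets on an obstacle,
and the defect in Brakke's inequality is exactly twice the measure of the collision set.
In two and three dimensions the solution is $C^{1,1}$ at almost every time.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$ and let $\{U_t\}_{t\ge0}$ be open subsets of $\Omega=(\R/\mathbb{Z})^d$.
We write $v$ and $h$ for the normal velocity vector and the mean curvature vector of $M_t=\partial U_t$.
Given open sets $O_+$ and $O_-$ at positive distance, the mean curvature flow with obstacles
requires $O_+\subset U_t\subset\Omega\setminus O_-$ and
\begin{equation}\label{law}
\begin{cases}
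v=h & \text{off }\partial O_+\cup\partial O_-,\\
v=0,\quad h\cdot\nu_\pm\le0 & \text{a.e. on }M_t\cap\partial O_\pm ,
\end{cases}
\end{equation}
where $\nu_\pm$ is the outer normal of $O_\pm$.
Without obstacles, global weak solutions were constructed by Brakke~\cite{brakke},
Chen-Giga-Goto~\cite{cgg}, and Evans-Spruck~\cite{es1}.
Almost every level set of a level set solution is a unit density Brakke flow \cite{es4,ilmanen},
and such flows are smooth almost everywhere \cite{brakke,kt}.
The singular set is known to have parabolic dimension at most $d-2$ for mean convex flows,
by White~\cite{white00}, and for outermost flows in $\R^3$, by Bamler-Kleiner~\cite{bk}
(see also \cite{cm}).

For the obstacle problem, Almeida-Chambolle-Novaga~\cite{acn} constructed weak solutions by minimizing movements.
Solutions of class $C^{1,1}$ exist for a short time \cite{acn,mn},
and the level set formulation is well posed \cite{mercier,ikk}.
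Takasao~\cite{takasao} obtained a global Brakke flow for $d=2,3$ from the Allen-Cahn equation,
and Nik-Takasao~\cite{nt} treated all dimensions with a boundary condition.
In \cite{takasao}, Brakke's inequality is proved away from the obstacles, and unit density for a short time.
Laux-Takasao~\cite{lt} showed that almost every level set is a distributional solution.
These results give no bound for the dimension of the singular set,
and do not describe the singularities on the obstacles.

Such singularities do occur, because an obstacle destroys the avoidance principle.
A sheet that rests on an obstacle can be hit by a second sheet, and then both disappear.
For concentric spheres this happens along a whole sphere, and it persists when the radii are changed
(see Remark~\ref{sharp} below). Hence the bound $d-2$ is false for \eqref{law}.

\bigskip

In this paper we prove the sharp partial regularity theorem for \eqref{law}, in all dimensions
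and with no convexity assumption (see Theorem~\ref{main} below).
We move $M_0$ and $\partial O_\pm$ in parallel by a small distance $s$.
For almost every $s$, the solution has bounded curvature and velocity, locally, outside a closed set
of locally finite $(d-1)$-dimensional parabolic measure.
Almost every point of this set is a collision of exactly two sheets on an obstacle.
Brakke's inequality holds across the obstacles, and it becomes an equality when the area lost in collisions is included.
For $d=2,3$ almost every time is regular.

To explain the proof, let $u$ be the level set solution.
The mean curvature of its level sets defines a locally finite measure $\mathfrak m$.
This estimate is due to Evans-Spruck~\cite{es4}, and to Laux-Takasao~\cite{lt} for obstacles.
Near a singular point on an obstacle, we show that almost all of the area in a cylinder of radius $r$
lies within $Cr^2$ of the obstacle. This forces $\mathfrak m$ to give mass $cr^{d+1}$
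to the part of the cylinder where $|u-s|\le Cr^2$, and a covering argument bounds the number of such cylinders.
For singularities other than collisions we obtain a higher concentration of $\mathfrak m$, from an interior ball estimate.
The global estimate of Andrews~\cite{andrews} fails at a collision.
We replace it by a local and one-sided estimate, which holds for almost every level
and remains valid up to the obstacle for the phase containing it.

Our two-point computation follows Andrews-Langford-McCoy~\cite{alm} and Brendle~\cite{brendle}.
Lemmas~\ref{cal} and \ref{clean} adapt the one-sided comparison and the expanding hole argument of White~\cite{white00}.
The idea of counting exceptional levels in a monotone family is taken from generic regularity theory \cite{fros,cms}.

\bigskip

The paper is organized as follows.
Section 2 contains notation and assumptions.
In Section 3 we introduce a regularized equation with forcing term and derive its basic estimates.
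In Section 4 we prove the interior ball estimate.
In Section 5 we pass to the limit and study tangent flows.
In Section 6 we state and prove the main theorem.

\section{Notation and assumptions}
Set $n=d-1$. Functions and sets on $\Omega$ are extended periodically.
In space-time we use the metric $\max\{|x-y|,|t-t'|^{1/2}\}$.
Its open balls are denoted by $P_r(X)$ and its Hausdorff measures by $\Pa^k$,
normalized to agree with $\Ha^k$ on time slices.
We write $W^{2,1}_p$ for the functions with two space derivatives and one time derivative in $L^p$.

\begin{definition}
A family of Radon measures $\{\mu_t\}$, integral for a.e.\ $t$ and with generalized mean curvature
$h\in L^2_{loc}(d\mu_tdt)$, is a Brakke flow on an open set $U$ if
\[
\int\phi\,d\mu_t\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\{(\nabla\phi-\phi h)\cdot h+\phi_t\}\,d\mu_tdt
\]
for all $t_1<t_2$ and all non-negative $\phi\in C^1_c(U\times[0,\infty))$.
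\end{definition}

A smooth family of properly embedded hypersurfaces is called a $K$-flow if $|v-h|\le K$.
We use the following known facts.
\begin{enumerate}
\item[(A)] (\cite[\S7]{ilmanen}, \cite[\S11]{white97}.)
A sequence of $K$-flows with locally bounded areas has a subsequence converging as measures at every time.
The limit is integral for a.e.\ $t$, and it is a Brakke flow on any open set where $v-h\to0$ locally uniformly.
Its tangent flows are integral Brakke flows, self-similar for $t<0$.
The Gaussian density $\Theta$ is at least $1$ on the support and upper semicontinuous under convergence.
In particular the space-time supports converge locally in the Hausdorff sense.
\item[(B)] (\cite{white97}, \cite{aa}.)
Outside a set of parabolic dimension at most $n-1$, every point of an $n$-dimensional Brakke flow in $\R^{n+1}$
has a tangent flow which, for $t<0$, is a static stationary cone invariant under at least $n-2$ independent translations.
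Such a cone is either an integer multiple of a hyperplane, or it has a \emph{junction}.
This means that near some point it consists of at least three distinct half-hyperplanes
with a common edge, each with constant multiplicity.
\end{enumerate}

\bigskip

Next we state the assumptions. Let $U_0\subset\Omega$ be open with smooth boundary $M_0$.
Let $O_\pm$ be open, possibly empty, with $C^{1,1}$ boundaries, and assume
$\overline{O_+}\subset U_0$ and $\overline{O_-}\cap\overline{U_0}=\emptyset$.
Let $d_0,d_\pm$ be the signed distance functions of $U_0,O_\pm$, positive inside.
Fix $s_0>0$ so small that $\dist(M_0,O_\pm)>10s_0$, $d_0$ is smooth on $\{|d_0|<5s_0\}$,
and $d_\pm$ is $C^{1,1}$ on $\{|d_\pm|<5s_0\}$. For $|s|<s_0$ we consider the data
\[
U_0^s=\{d_0>s\},\qquad O_+^s=\{d_+>s\},\qquad O_-^s=\{d_->-s\}.
\]
Let $\Psi$ be smooth, odd, nondecreasing, concave on $[0,\infty)$, equal to the identity on $[-3s_0,3s_0]$,
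and constant on $[4s_0,\infty)$. Set
\[
u_0=\Psi(d_0),\qquad u^-=\Psi(d_+),\qquad u^+=-\Psi(d_-).
\]
By \cite{mercier,ikk} there is a unique continuous $u$ with $u(\cdot,0)=u_0$ and $u^-\le u\le u^+$
which is a viscosity subsolution of
\begin{equation}\label{ls}
u_t=|\nabla u|\dv(\nabla u/|\nabla u|)
\end{equation}
where $u>u^-$, and a supersolution where $u<u^+$.
The level set solution for the above data is $U_t=\{u(\cdot,t)>s\}$, $M_t=\{u(\cdot,t)=s\}$.
The problem is symmetric under $(u,s,O_+,O_-)\mapsto(-u,-s,O_-,O_+)$.
We often state results for one sign only.

\section{Level set equation with forcing term}
Let $u^\pm_\eps$ be the mollification of $u^\pm$ at scale $\eps$.
For small $\eps$ we have $u^-_\eps\le u_0\le u^+_\eps$, $|\nabla u^\pm_\eps|\le1$, and $|\nabla^2u^\pm_\eps|\le C_0$.
Let $\beta=\beta_\eps$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$ and $\beta(\eps^2)\ge\eps^{-2}$.
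As in \cite{es1,lt}, we consider
\begin{equation}\label{reg}
\begin{gathered}
u^\eps_t=W\Big(\dv\frac{\nabla u^\eps}{W}+g\Big),\qquad u^\eps(\cdot,0)=u_0,\\
W=\sqrt{\eps^2+|\nabla u^\eps|^2},\qquad g=\beta(u^-_\eps-u^\eps)-\beta(u^\eps-u^+_\eps).
\end{gathered}
\end{equation}
For $(x,z)\in\R^d\times\R$ put
\[
w=u^\eps(x,t)-\eps z,\qquad \Gamma^\sigma_t=\{w(\cdot,t)=\sigma\},\qquad
\nu=\frac{\nabla w}{|\nabla w|},\qquad J=\frac1{|\nabla w|}.
\]
Let $A$ be the second fundamental form of $\Gamma^\sigma_t$ with respect to $\nu$, and $H=\operatorname{tr}A=-\dv\nu$.
The graphs $\Gamma^\sigma_t$ move with velocity $S\nu$, where $S=H-g=-Ju^\eps_t$.
We write $\Box=\partial_t-\Delta_\Gamma$, with the time derivative in the normal direction,
and $d\pi^\sigma=d\Ha^d\lfloor_{\Gamma^\sigma_t}dt$.
Constants are independent of $\eps$, which is always small.

\begin{proposition}\label{basic}
Equation \eqref{reg} has a global smooth solution, $u^\eps\to u$ locally uniformly, and
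\begin{enumerate}
\item $|\nabla u^\eps|\le1$, $|u^\eps_t|\le C$, and $u^-_\eps-\eps^2\le u^\eps\le u^+_\eps+\eps^2$;
\item $|g|\le K:=2dC_0$ wherever $|u^\eps|\le2s_0$;
\item $\int_{\Omega\cap\{|u^\eps|\le2s_0\}}|H|\,dx\le C$ for all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $g$ is nonincreasing in $u^\eps$, the comparison principle holds.
The functions $u^\eps(x+y,t)+|y|$ and $u^+_\eps+\eps^2$ are supersolutions, and $u^-_\eps-\eps^2$ is a subsolution.
The maximum principle also applies to $u^\eps_t$, and $g=0$ at $t=0$.
This gives (1) and global existence. The convergence follows from the stability of viscosity solutions and the uniqueness of $u$.

For (2), suppose $g>0$ at $(x,t)$ and $\sigma:=u^\eps(x,t)\in[-2s_0,2s_0]$. Set
\begin{equation}\label{psi}
\psi=u^-_\eps-\eps z-\sigma,
\end{equation}
so that $g=\beta(\psi)$ on $\Gamma^\sigma\cap\{u^\eps\le u^+_\eps\}$.
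By (1), $|\nabla\psi|\ge1/2$ at $\xi=(x,0)$.
Hence $\psi\ge\psi(\xi)>0$ on a closed ball of radius $1/(2C_0)$ containing $\xi$.
This ball lies in $\{w>\sigma\}$ at $t=0$.
Where $\Gamma^\sigma$ first touches it, we have $H\le K$ and $H-g\ge0$.
Thus $\beta(\psi(\xi))\le K$. The case $g<0$ is symmetric.

For (3), let $V=u^\eps_t/W=\dv(\nabla u^\eps/W)+g$.
Then $V_t=\dv(a\nabla u^\eps_t)+g_uu^\eps_t$ with a positive matrix $a$ and $g_u\le0$.
Multiplying by an approximation of $\operatorname{sgn}u^\eps_t=\operatorname{sgn}V$, we see that $\int_\Omega|V|\,dx$ is nonincreasing.
At $t=0$ we have $V=p(d_0)\Delta d_0+p'(d_0)$, where $p=\Psi'/\sqrt{\eps^2+\Psi'^2}$ has total variation at most $2$.
So $\int_\Omega|V|\,dx\le C$, and (3) follows from (2).
\end{proof}

From now on $|\sigma|\le s_0$. Then $\Gamma^\sigma$ is a $K$-flow in $\{|z|<s_0/\eps\}$, and we work in bounded ranges of $z$.
Fix $r_1>0$ so small that $|u^\eps|\le2s_0$ within distance $10r_1$ of this part of $\Gamma^\sigma$.
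For a Lipschitz function $\eta\ge0$ with compact support, the divergence theorem gives
\begin{equation}\label{div}
\int_{\Gamma^\sigma_t}\eta=-\int_{\{w>\sigma\}}\dv(\eta\nu)=\int_{\{w<\sigma\}}\dv(\eta\nu),
\qquad
2\int_{\Gamma^\sigma_t}\eta\le\int(\eta|H|+|\nabla\eta|).
\end{equation}
In particular the area of $\Gamma^\sigma_t$ in balls of radius $r_1$ is uniformly bounded.

Next we recall the monotonicity formula \cite{huisken,ecker}.
For $Y=(\xi,t_0)$ let $\rho=(4\pi(t_0-t))^{-d/2}e^{-|\cdot-\xi|^2/4(t_0-t)}$.
For $r\le r_1$ let $\eta_r$ be a standard cut-off function for $B_{r/2}(\xi)\subset B_r(\xi)$.

\begin{proposition}
If $f\ge0$ is locally Lipschitz and $\Box f\le a$ in the sense of distributions, with a constant $a\ge0$, then for $t<t_0$
\begin{equation}\label{mono}
\frac{d}{dt}\int_{\Gamma^\sigma_t}f\eta_r^2\rho\le\int_{\Gamma^\sigma_t}(a+K^2f)\eta_r^2\rho
+\frac{C}{r^{d+2}}\int_{\Gamma^\sigma_t\cap B_r(\xi)}f .
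\end{equation}
\end{proposition}

\begin{proof}
Put $\Phi=\eta_r^2\rho$ and $\tilde H=H-\partial_\nu\log\Phi$. The left-hand side equals
\[
\int\Phi\,\Box f-\int f\Phi(\tilde H^2-g\tilde H)
+\int f\Big(\Phi_t+\dv_\Gamma\nabla\Phi+\frac{(\partial_\nu\Phi)^2}{\Phi}\Big).
\]
The last bracket vanishes on $B_{r/2}(\xi)$ and is at most $Cr^{-d-2}$ elsewhere.
\end{proof}

We record the usual consequences, for $r\le\min\{r_1,\sqrt{t_0}/2\}$.
The area ratios are uniformly bounded, and $\pi^\sigma(P_r(Y))\ge cr^{d+2}$ if $Y\in\Gamma^\sigma$.
The evolution of the localized area gives
\begin{equation}\label{diss}
\int_{P_r(Y)}(H^2+S^2)\,d\pi^\sigma\le Cr^d .
\end{equation}
If $\Box f\le0$ and $Y\in\Gamma^\sigma$, then $f(Y)\le Cr^{-d-2}\int_{P_r(Y)}f\,d\pi^\sigma$.
By the standard iteration over nested cylinders, for every $p>0$
\begin{equation}\label{mvi}
f(Y)^p\le C_pr^{-d-2}\int_{P_r(Y)}f^p\,d\pi^\sigma .
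\end{equation}
Finally, $\Theta(Y,r):=e^{K^2r^2}\int_{\Gamma^\sigma_{t_0-r^2}}\eta_{r_1}^2\rho+Cr^2$ is nondecreasing in $r$.

We use the local regularity theorem in the following form.
See \cite{white05}, and \cite{kt,st} for bounded forcing terms; the $W^{2,1}_p$ bound follows from the $C^{1,\alpha}$ bound by linear theory.

\begin{theorem}\label{local}
Fix $p>d+2$. There is $\delta_0>0$ such that the following holds, after decreasing $r_1$.
For $X\in\Gamma^\sigma$ at time $t$, let $R(X)$ be the supremum of $r\le\min\{r_1,\sqrt t/2\}$
such that $\Theta(\cdot,r)\le1+\delta_0$ on $P_r(X)$.
Then $\Gamma^\sigma\cap P_{\delta_0R(X)}(X)$ is a single graph.
After scaling $R(X)$ to $1$, its $W^{2,1}_p$ norm is at most $C$.
\end{theorem}

Note that $R$ is positive and $1$-Lipschitz on $\Gamma^\sigma$.

\section{Interior ball estimate}
For $\xi\in\Gamma^\sigma_t$ define
\[
Z(\xi,t)=\sup_{\xi'\in\Gamma^\sigma_t\setminus\{\xi\}}\frac{2(\xi'-\xi)\cdot\nu(\xi)}{|\xi'-\xi|^2}.
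\]
Thus $1/Z$ is the radius of the largest ball in $\{w>\sigma\}$ that touches $\Gamma^\sigma_t$ at $\xi$.
The principal curvatures satisfy $\lambda_i\le Z$. We first show that a small power of $Z$ is integrable.

\begin{lemma}\label{integr}
For $T>1$ let $D=\Omega\times[-2,2]\times[1/T,T]$. There are $\alpha>0$ and $C$ such that
$\int_{-s_0}^{s_0}\int_DZ^\alpha\,d\pi^\sigma d\sigma\le C$.
\end{lemma}

\begin{proof}
We claim that for every $\theta>0$ there is $\gamma\in(0,1/2)$ such that, if $X\in\Gamma^\sigma$ is near $D$, $r\le\gamma$, and
\begin{equation}\label{quiet}
\int_{P_{4r}(X)}S^2\,d\pi^\sigma\le\gamma r^d,\qquad \iint_{P_{4r}(X)}|H|\,dx\,dz\,dt\le\gamma r^{d+2},
\end{equation}
then $\pi^\sigma(P_r(X)\cap\{R<\gamma r\})\le\theta r^{d+2}$.

Otherwise take counterexamples with $\gamma\to0$, and scale $r$ to $1$.
Then $S$ and $H=S+g$ tend to zero in $L^2(\pi^\sigma)$.
So a subsequence converges in $B_4$, at all times, to one stationary integral varifold $V$.
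By \eqref{div}, $2\|V\|(\eta)\le\int|\nabla\eta|$ for all $\eta\ge0$.
Blow up at a point where $V$ has a tangent plane, and let $\eta$ concentrate near this plane.
We find that the multiplicity is one.
By Allard's theorem \cite{allard}, $V$ is smooth with multiplicity one outside a closed $\|V\|$-null set.
Near each smooth point, $R$ is bounded below along the sequence.
Hence $\pi^\sigma(P_1\cap\{R<\gamma\})\to0$, a contradiction.

Let $D_r$ be the $2r$-neighborhood of $D$, and set
$a(r)=\int_{-s_0}^{s_0}\pi^\sigma(D_r\cap\{R<r\})\,d\sigma$.
For each $\sigma$ choose a maximal $r$-separated set $\{X_j\}$ in $\Gamma^\sigma\cap D_{\gamma r}\cap\{R<\gamma r\}$.
The sets $\Gamma^\sigma\cap P_{r/2}(X_j)$ are disjoint, lie in $D_r\cap\{R<r\}$, and have measure at least $cr^{d+2}$.
If $\theta\le c/2$, the cylinders satisfying \eqref{quiet} therefore contribute at most $a(r)/2$ to $a(\gamma r)$.
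By \eqref{diss}, the first condition in \eqref{quiet} fails for at most $Cr^{-d}$ indices.
The second fails for at most
\[
Cr^{-d-2}\iint_{D_{3r}\cap\{|w-\sigma|\le Cr\}}|H|
\]
indices. By Proposition~\ref{basic}, the integral of this number in $\sigma$ is at most $Cr^{-d-1}$.
Thus $a(\gamma r)\le a(r)/2+Cr$ for small $r$. It follows that $a(r)\le Cr^{2\alpha}$ for some $\alpha\in(0,1/2]$.

Cover $\{r\le R<2r\}$ by cylinders of radius $cr$ with bounded overlap, centered in this set.
In each of them $\Gamma^\sigma$ is the graph of a function $f$ as in Theorem~\ref{local}.
By Morrey's inequality, $Z\le C/r+C(\mathcal M|\nabla^2f|^p)^{1/p}$, where $\mathcal M$ is the local maximal operator in space.
So the mean value of $(rZ)^\alpha$ on each cylinder is bounded.
Summing over dyadic $r$, we bound the integral by $C+C\sum r^{-\alpha}a(3r)\le C$.
\end{proof}

The next lemma allows contact with $O_+$. The convexity of $\beta$ is essential here.

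\begin{lemma}\label{sub}
Let $B\subset\R^d$ be a ball and $I\subset[-s_0,s_0]$ an interval with $\inf_{3B}u^+>\sup I$. Set $q=(d-1)/2$.
There is $C_1$ such that $f=((Z/J)^q-C_1^q)_+$ satisfies $\Box f\le0$ on
$\Gamma^\sigma\cap(2B\times[-2,2])$ for $\sigma\in I$ and $t>0$, in the sense of distributions.
\end{lemma}

\begin{proof}
On $3B\times[-3,3]$ we have $g=\beta(\psi)\ge0$, with $\psi$ as in \eqref{psi}.
Since $\Box\nu=|A|^2\nu+\nabla_\Gamma g$ and $\nu_z=-\eps J$,
\begin{equation}\label{eqJ}
\Box\log J=|A|^2+|\nabla_\Gamma\log J|^2+\beta'(\psi)\,(J^{-1}-\partial_\nu\psi).
\end{equation}
We have $J\ge1/2$ and $|H|\le CJ$. Take $C_1\ge C_0$ large and work where $Z>C_1J$.
Then $|H|\le Z$, and every point $\xi'$ realizing $Z$ lies in $3B\times[-3,3]$.
From $\lambda_i\le Z$ and $|H|\le Z$ we get
\begin{equation}\label{pinch}
0\le Z-\lambda_i\le2Z/k,\qquad k:=2/(d+1).
\end{equation}
We claim that
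\begin{equation}\label{eqZ}
\Box\log Z\le|A|^2+(1-k)|\nabla_\Gamma\log Z|^2+\beta'(\psi)\,(C_0Z^{-1}-\partial_\nu\psi).
\end{equation}
By Taylor's formula, $Z$ is locally a supremum of functions with uniformly bounded $C^2$ norms (cf.\ \cite{brendle}).
So it is semiconvex, and it suffices to prove \eqref{eqZ} at points where $Z$ is twice differentiable.
Let $e_i$ be principal directions at such a point $\xi$.

First suppose that the supremum is attained at $\xi'\ne\xi$.
Put $\omega=\xi'-\xi$, $l=\omega\cdot\nu$, $y_i=\omega\cdot e_i/l$, and
$\Phi(\omega,\nu)=\log(2\omega\cdot\nu/|\omega|^2)$.
Let $\nu'$ and $e_i'$ be the reflections of $\nu$ and $e_i$ in $\omega^\perp$.
Then $\nu'=\nu(\xi')$, $\Phi_\omega=\nu'/l$, and $\Phi_\nu=\omega/l$.
The function $\log Z-\Phi$ has a zero minimum at $(\xi,\xi',t)$.
The first order condition gives $\nabla_i\log Z=(Z-\lambda_i)y_i$.

Now differentiate twice along the pairs of geodesics with tangents $(e_i,e_i')$.
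The velocity of $\omega$ is $-Zy_i\omega$, and that of $\nu$ is $-\lambda_ie_i$.
We have $\Phi_{\omega\omega}(\omega,\omega)=1$ and $\Phi_{\nu\nu}=-\omega\otimes\omega/l^2$.
The mixed term vanishes, because $\Phi_\nu$ is homogeneous of degree zero in $\omega$. Therefore
\[
\Box\log Z\le|A|^2+\sum_i(\lambda_i^2-Z^2)y_i^2
+\frac{\omega\cdot\nabla_\Gamma g(\xi)+g(\xi)\,\nu\cdot\nu'-g(\xi')}{l}.
\]
By \eqref{pinch}, $\lambda_i^2-Z^2\le(1-k)(Z-\lambda_i)^2$.
By convexity, $g(\xi')\ge g(\xi)+\beta'(\psi)(\omega\cdot\nabla\psi-C_0|\omega|^2/2)$.
Since $g(\xi)\ge0$, the last fraction is at most $\beta'(\psi)(C_0/Z-\partial_\nu\psi)$. This proves \eqref{eqZ} in this case.

Otherwise $Z=\lambda_1=A_{11}$ at $\xi$, where $\lambda_1$ is the largest principal curvature.
Along the geodesic in the direction $e_1$, the quotient defining $Z$ equals
$\lambda_1+\tau\nabla_1A_{11}/3+O(\tau^2)$. Hence $\nabla_1A_{11}=0$.
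Extend $e_i$ by parallel transport in space and time, and let $x_i$ be normal coordinates. Set
\[
e=e_1+x_1\sum_{j\ge2}b_je_j,\qquad b_j=\frac{k\nabla_jA_{11}}{2Z},\qquad G=\frac{A(e,e)}{|e|^2}.
\]
Then $G$ touches $Z$ from below at $(\xi,t)$. There, by the Codazzi equation and \eqref{pinch},
\[
\Delta_\Gamma G=(\Delta A)_{11}+\sum_{j\ge2}\big(4b_j\nabla_jA_{11}-2b_j^2(Z-\lambda_j)\big)
\ge(\Delta A)_{11}+\frac{k|\nabla_\Gamma G|^2}{Z}.
\]
Moreover $(\nabla_t-\Delta)A=|A|^2A-\nabla^2_\Gamma g-gA^2$, and
$-\nabla^2_\Gamma g(e_1,e_1)\le\beta'(\psi)(C_0-Z\partial_\nu\psi)$. Again \eqref{eqZ} follows.

Subtract \eqref{eqJ} from \eqref{eqZ}. The terms with $\beta'$ have a non-positive sum, as $Z\ge C_0J$.
Since $(1-k)|a|^2-|b|^2\le q|a-b|^2$ for all vectors $a,b$, we obtain
$\Box\log(Z/J)\le q|\nabla_\Gamma\log(Z/J)|^2$. This means $\Box(Z/J)^q\le0$.
\end{proof}

We now transfer these estimates to $u$.

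\begin{proposition}\label{balls}
For a.e.\ $s\in(-s_0,s_0)$ the following holds.
Let $X=(x_0,t_0)$ satisfy $t_0>0$, $u(X)=s$, and $x_0\notin\partial O^s_-$.
Then there are $c,r>0$ such that, whenever $(x,t)\in P_r(X)$, $0<\delta\le r$, and $u(x,t)\ge s+\delta$,
the point $x$ lies in a closed ball of radius $c\sqrt\delta$ on which $u(\cdot,t)>s$.
\end{proposition}

\begin{proof}
We have $u^+(x_0)>s$. By a countable covering, we may fix $B$ and an open $I$ as in Lemma~\ref{sub}, fix $T>1$,
and consider only $s\in I$, $x_0\in B$, and $1/T<t_0<T$.
Let $F_\eps(\sigma)$ be the supremum of $Z/J$ on $\Gamma^\sigma\cap(B\times[-1,1]\times[1/T,T])$.
Lemma~\ref{sub}, \eqref{mvi}, and Lemma~\ref{integr} give $\int_IF_\eps^\alpha\,d\sigma\le C$.
Along a sequence $\eps\to0$, $F_\eps^\alpha\,d\sigma$ converges to a finite measure.
At a.e.\ $s$ this measure has finite upper density.
For such $s$ there is $\Lambda$ such that, for each small $\delta$ and all sufficiently small $\eps$ in the sequence,
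\[
|\{\sigma\in[s,s+\delta]:F_\eps(\sigma)>\Lambda\}|\le\delta/8 .
\]

Put $\varrho=\sqrt{\delta/(4\Lambda)}$ and let $u(x,t)\ge s+\delta$.
We may assume that a segment of length at most $\varrho$ runs from a point where $u(\cdot,t)\le s$ to $x$.
On this segment $u^\eps(\cdot,t)$ takes each value in $[s+\delta/4,s+3\delta/4]$ with non-negative slope.
The values taken with slope in $[0,\delta/(4\varrho)]$ have measure at most $\delta/4$.
So some value $\sigma\ge s+\delta/4$ with $F_\eps(\sigma)\le\Lambda$ is taken at a point $y$ with slope at least $\delta/(4\varrho)=\Lambda\varrho$.

The interior ball of radius $|\nabla w|/\Lambda$ at $(y,0)$ meets $\{z=0\}$ in the ball
with center $y+\nabla u^\eps(y)/\Lambda$ and radius $|\nabla u^\eps(y)|/\Lambda\ge\varrho$.
Its chord from $y$ in the direction of $x$ has length at least $2\varrho$.
Thus $x$ lies in a closed ball of radius $\varrho$ on which $u^\eps(\cdot,t)\ge s+\delta/4$. Let $\eps\to0$.
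\end{proof}

\section{Limit flow and tangent flows}
Fix a summable sequence $\eps_i$ along which $|H|\chi_{\{|u^{\eps}|\le2s_0\}}\,dxdt$ converges to a Radon measure $\mathfrak m$ on $\Omega\times[0,\infty)$.
By the coarea formula, $\iint_{\{|z|\le L,\,t\le L\}}|\nu_z|\,d\pi^\sigma d\sigma\le C_L\eps$ in one period.
Hence, for a.e.\ $s$, we have $\nu_z\to0$ in $L^1_{loc}(\pi^s)$ along $\eps_i$.
Only countably many $s$ are local extreme values of $u$, because each is the maximum or minimum of $u$ on a rational cylinder.
Only countably many sets $\{u=s\}$ have positive Lebesgue measure.
We fix $s$ outside all these exceptional sets, such that Proposition~\ref{balls} holds for both signs.

By (A), a subsequence of $\Gamma^s_t$ converges to measures $\tilde\mu_t$.
For $\eta\in C^1_c(\R^{d+1})$ the first variation formula gives
$\int_{\Gamma}\partial_z\eta=\int_\Gamma\nu_z(\partial_\nu\eta-H\eta)$.
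With \eqref{diss}, this shows that $\tilde\mu_t$ is invariant in $z$ for a.e.\ $t$.
Define $\mu_t(\phi)=\tilde\mu_t(\phi\,\vartheta(z))$, where $\vartheta\ge0$ is a fixed test function with integral one.
Then $\tilde\mu_t=\mu_t\times\mathscr L^1$ for a.e.\ $t$, and $\mu_0=\Ha^n\lfloor_{\partial U^s_0}$.
Moreover $\{\mu_t\}$ is a Brakke flow off $\overline{O^s_+\cup O^s_-}$.

For $t>0$ the space-time support of this flow is $M:=\{u=s,\ t>0\}$.
Indeed, $u^{\eps}=s+\eps z$ on $\Gamma^s$, which gives one inclusion.
Conversely, $u-s$ takes both signs near any point of $M$.
So that point is a limit of points of $\Gamma^s\cap\{z=0\}$, and (A) applies.

If $\Theta(X)=1$, then Theorem~\ref{local} applies to the approximations near $X$, uniformly in $i$.
So near $X$ the flow is a $W^{2,1}_p$ graph of multiplicity one, with $u>s$ on one side and $u<s$ on the other.
We define the singular set
\[
\mathcal S=\{X\in M:\Theta(X)>1\}.
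\]
It is closed in $\{t>0\}$. To estimate it, we use the densities
\[
\mathcal D(X,\kappa)=\limsup_{r\to0}\frac{\mathfrak m\big(\overline{P_r(X)}\cap\{|u-s|\le\kappa r^2\}\big)}{\kappa\,r^{n+2}} .
\]

\begin{lemma}\label{cover}
Fix $\kappa_0,c_0>0$. For a.e.\ $s$, the set $\{\mathcal D(\cdot,\kappa_0)>c_0\}$ has finite $\Pa^n$ measure in $\Omega\times(0,T]$ for every $T$,
and $\mathcal N:=\{X:\lim_{\kappa\to0}\mathcal D(X,\kappa)=\infty\}$ is $\Pa^n$-null.
\end{lemma}

\begin{proof}
Fix $T,\kappa,\Lambda$, and let $E_s=\{\mathcal D(\cdot,\kappa)>\Lambda,\ t\le T\}$.
The sets $\overline{P_r(X)}\times[s-\kappa r^2,s+\kappa r^2]$ are the balls of a metric on the space of pairs $(X,s)$.
Push $\mathfrak m$ forward by $X\mapsto(X,u(X))$ and apply the $5r$-covering lemma.
We get a cover of $\bigcup_sE_s\times\{s\}$ by balls with arbitrarily small radii $5r_j$ and $\sum\kappa r_j^{n+2}\le C_T/\Lambda$.
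Each ball meets an interval of levels of length $50\kappa r_j^2$.
By Fatou's lemma, $\Pa^n(E_s)$ is bounded by a measurable function of $s$ with integral at most $C_T/\Lambda$, uniformly in $\kappa$.
This proves the first claim. For the second, take $\kappa=1/j$, apply Fatou's lemma as $j\to\infty$, and let $\Lambda\to\infty$.
\end{proof}

Lower bounds for $\mathcal D$ come from the following comparison. For $X=(x_0,t_0)$ and small $\kappa r^2$, put
\[
b(t)=\liminf_{i\to\infty}\int_{B_r(x_0)\cap\{|u(\cdot,t)-s|<\kappa r^2\}}|H|\,dx .
\]
By Fatou's lemma, $\int_{t_0-r^2}^{t_0}b\,dt\le\mathfrak m(\overline{P_r(X)}\cap\{|u-s|\le\kappa r^2\})$.

\begin{lemma}\label{cal}
For a.e.\ $t$ the following holds.
Let $0\le\eta\le1$ be Lipschitz with support in $B_r(x_0)$.
Let $G$ be an open set of locally finite perimeter, possibly empty, with $u(\cdot,t)>s$ on $\overline G\cap\spt\eta$.
If $u(\cdot,t)<s+\kappa r^2$ on $E:=(\spt\eta\cap\{u(\cdot,t)\ge s\})\setminus G$, then
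\[
\int\eta\,d\mu_t\le\int\eta\,d\|\nabla\chi_G\|+\int_E|\nabla\eta|\,dx+b(t).
\]
\end{lemma}

\begin{proof}
Apply the first identity in \eqref{div} to $\eta(x)\vartheta(z)$.
Within the support, $\{w>s\}$ contains $G\times\R$ for large $i$, and the rest of it lies over any given neighborhood of $E$.
Estimate the integral over $G\times\R$ by the divergence theorem and $|\nu|=1$. Estimate the rest pointwise, and let $i\to\infty$.
This gives the claim with an error $C\int|\vartheta'|$.
For a.e.\ $t$ we may use any $\vartheta$ with integral one, so the error is arbitrarily small.
\end{proof}

We first consider points on an obstacle.

\begin{lemma}\label{contact}
Let $X=(x_0,t_0)\in M$ with $x_0\in\partial O^s_+$, and let $\Pi$ be the tangent hyperplane of $\partial O^s_+$ at $x_0$.
Then $\Theta(X)$ is an integer. Every tangent flow at $X$ is supported in $\Pi$, and equals $\Theta(X)\Ha^n\lfloor_\Pi$ for $t<0$.
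If $\Theta(X)\ge2$, then $\mathcal D(X,\kappa_0)>c_0$, where $\kappa_0,c_0>0$ are independent of $X$ and $s$.
\end{lemma}

\begin{proof}
Take $x_0=0$ and $\nabla u^-(0)=-e_d$. Set $k=s-u^-$ and $\tilde k=x_d+C_0|x|^2$.
Then $0\le k\le\tilde k$ on $\{u\le s\}$.
For $0<l\le1$ the function $f=(l-\tilde k)_+$ satisfies $\Box f\le C$ on $\Gamma^s$ near $X$.
Apply \eqref{mono} with $r=r_1$, let $i\to\infty$, and let the final time tend to $t_0$. We obtain
\[
l\,\Theta(X)\le\int f\eta_{r_1}^2\rho\,d\tilde\mu_{t_0-\tau}+C\tau
\le l\Big(\Theta(X)+o(1)-\int_{\{\tilde k\ge l\}}\eta_{r_1}^2\rho\,d\tilde\mu_{t_0-\tau}\Big)+C\tau
\]
as $\tau\to0$. Hence, for each $L\ge1$ and a.e.\ $t\in[t_0-r^2,t_0-r^2/2]$,
\begin{equation}\label{harnack}
r^{-n}\mu_t(B_{Lr}\cap\{\tilde k\ge l\})\le C_L\big(o(1)+r^2/l\big)\qquad\text{as }r\to0 .
\end{equation}
The choice $l=r^{3/2}$ shows that every tangent flow is supported in $\Pi$ for $t<0$.
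By avoidance of spheres this remains true for $t\ge0$.
The constancy theorem and integrality give the first assertions.

Now take $l=\kappa_0r^2/3$ and $\eta=\chi(k/l)\zeta(x/r)$.
Here $\chi(\tau)=\min\{1,(2-\tau)_+\}$, and $\zeta$ is a fixed radial cut-off function in $B_1$.
Put $m=\int_\Pi\zeta$.
On $E=\spt\eta\cap\{u\le s\}$ we have $0\le k\le2l$, and thus $u\ge u^-\ge s-2l$.
Since $|\nabla k|=1$, we also have $\int_E|\nabla\eta|\le(m+o(1))r^n$.
Lemma~\ref{cal} for the opposite sign, with $G=\emptyset$, and \eqref{harnack} give
\[
r^{-n}b(t)\ge(\Theta(X)-1)m-C/\kappa_0-o(1)
\]
for a.e.\ $t\in[t_0-r^2,t_0-r^2/2]$. Choose $\kappa_0$ so that $C/\kappa_0\le m/2$, and integrate in $t$.
\end{proof}

From now on we also assume that $s$ satisfies Lemma~\ref{cover} with these constants.

Suppose that a tangent flow at $X$, along scales $r_k\to0$, is $Q\Ha^n\lfloor_\Pi$ for $t<0$, with a hyperplane $\Pi$.
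By the convergence of supports, we may assume that the rescaled functions
$u_k(x,t)=r_k^{-2}(u(x_0+r_kx,t_0+r_k^2t)-s)$
eventually have a fixed sign on compact subsets of each side of $\Pi$, for $t<0$.
Let $j\in\{0,1,2\}$ be the number of sides on which this sign is positive.

\begin{lemma}\label{null}
Let $X=(x_0,t_0)\in M$. Then $X\in\mathcal N$ in each of the following cases.
\begin{enumerate}
\item $x_0\notin\partial O^s_-$, and some tangent flow is as above with $Q>j$.
\item $x_0\notin\partial O^s_+\cup\partial O^s_-$, and some tangent flow is, for $t<0$, a static cone with a junction.
\end{enumerate}
\end{lemma}

\begin{proof}
We use rescaled variables, and write $b_k$ for the rescaled $b$, normalized by $r_k^{-n}$.
Then $\kappa\mathcal D(X,\kappa)\ge\int_{-1}^0\liminf_kb_k(t)\,dt$.
Fix a small $\kappa>0$ and a typical $t\in(-1,0)$.
By Proposition~\ref{balls}, for large $k$ every point of $B_1$ with $u_k\ge\kappa/2$
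lies in a closed ball of radius $\varrho=c\sqrt\kappa$ on which $u_k>0$.
Here $c$ is independent of $\kappa$, $t$, and $k$.

(1) Let $\Pi=\{x_d=0\}$. In $B_2$ the sets $\{u_k(\cdot,t)=0\}$ converge to $\Pi$ in the Hausdorff sense,
and lie in slabs $\{|x_d|\le l_k\}$ with $0<l_k\to0$.
Cover the compact set $\overline{B_{1/2}}\cap\{u_k\ge\kappa/2,\ |x_d|\le2l_k\}$
by finitely many open balls of radius about $\varrho$, with closures in $\{u_k>0\}$.
Let $G_k$ be the union of these balls and of those half-spaces $\{\pm x_d>2l_k\}$ on which $u_k>0$ in $B_2$.

None of the balls meets $\{u_k=0\}$.
So each of them lies on a positive side of $\Pi$, except for a cap of height $o(1)$.
Hence $\partial G_k\cap B_{1/2}$ is contained in $j$ graphs over $\Pi$, whose heights and Lipschitz constants tend to zero.
Fix a cut-off function $\eta$ in $B_{1/2}$ with $\eta(0)=1$.
The set $E$ in Lemma~\ref{cal} lies in $\{|x_d|\le2l_k\}$, and $u_k<\kappa/2$ on it. Therefore
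\[
\liminf_kb_k(t)\ge(Q-j)\int_\Pi\eta ,
\]
and $\mathcal D(X,\kappa)\ge c/\kappa$.

(2) Choose the junction in $B_{1/2}$, and use local coordinates $(y,y')\in\R^2\times\R^{n-1}$ in which its edge is $\{y=0\}$.
Let $p_1,\dots,p_N\in\R^2$ be the unit vectors along the half-hyperplanes, with $N\ge3$.
By stationarity, the angles between consecutive $p_i$ are less than $\pi$.
So a ball of radius $\varrho$ that is disjoint from the cone stays at distance $c'\varrho$ from the edge.
Proposition~\ref{balls} applies to both signs.
Thus, for large $k$, we have $|u_k|<\kappa$ near the junction on $\{|y|\le\gamma\}$, where $\gamma=c'\varrho/2$.

Let $\|\cdot\|$ be the gauge of the polygon with vertices $p_i$, and let $L<2N$ be its perimeter.
Take $\eta=(1-\|y\|/\gamma)_+\zeta(y')$ with a fixed cut-off function $\zeta$.
The integral of $\eta$ over the cone is at least $\frac12N\gamma\int\zeta$,
while $\int|\nabla\eta|\le\frac12L\gamma\int\zeta+C\gamma^2$.
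Add the inequalities of Lemma~\ref{cal} for the two signs, with $G=\emptyset$.
Since $\{u(\cdot,t)=s\}$ is Lebesgue null for a.e.\ $t$, we get
\[
2\liminf_kb_k(t)\ge\tfrac12(2N-L)\gamma\int\zeta-C\gamma^2 .
\]
Hence $\mathcal D(X,\kappa)\ge c/\sqrt\kappa$ for small $\kappa$.
\end{proof}

\begin{definition}
A point $X=(x_0,t_0)\in M$ with $x_0\in\partial O^s_+$ is a \emph{collision point} if $\Theta(X)=2$ and $j=2$.
Collision points on $\partial O^s_-$ are defined with the opposite sign.
We denote the set of all collision points by $\mathcal C$.
\end{definition}

By Lemma~\ref{contact}, for every $\theta>0$ and all small $r$, the set $M\cap P_r(X)$ lies within $\theta r$ of $x_0+\Pi$.
So, by continuity, $j$ does not depend on the sequence of scales.
At a collision point a thin layer of the other phase is pinched against the obstacle. We show that it disappears at once.

\begin{lemma}\label{clean}
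Let $X=(x_0,t_0)\in\mathcal C$ and $L\ge1$. Then there is $r>0$ such that
\[
M\cap P_r(X)\cap\{t-t_0>|x-x_0|^2/L\}=\emptyset .
\]
\end{lemma}

\begin{proof}
We may assume that $X=0$, $0\in\partial O^s_+$, and $\Pi=\{x_d=0\}$. Write $x=(x',x_d)$.
Set $\Lambda=L+2n+1$ and $f=|x'|^2-\Lambda x_d^2-Lt$.
Choose $\theta>0$ small depending on $\Lambda$. Since $j=2$, there is $r_0$ such that
\begin{equation}\label{thin}
x_d^2\le\theta(|x|^2+|t|)\qquad\text{on }\{u\le s\}\cap P_{2r_0}(0).
\end{equation}
We may also assume that $u<u^+$ in $P_{2r_0}(0)$. For $\sigma<s$ let
$E=\{u\le\sigma,\ |x|\le r_0,\ 0\le t\le r_0^2/(4L)\}$.
Since $0\notin E$, \eqref{thin} shows that $f>0$ on the parts of $E$ where $t=0$ or $|x|=r_0$.

Suppose that $f$ vanishes somewhere on $E$, and take such a point with the smallest $t$.
The function $\chi_{\{u>\sigma\}}$ is a viscosity supersolution of \eqref{ls}, and $-f$ touches it from below there for earlier times.
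Also $|x'|^2\ge Lt>0$ at this point.
So \eqref{thin} implies that $e=\nabla f/|\nabla f|$ satisfies $e_d^2\le1/2$. We conclude that
\[
0\ge f_t-\Delta f+\nabla^2f(e,e)\ge-L-2n+2\Lambda(1-e_d^2)>0,
\]
a contradiction. Thus $f>0$ on $E$.

Letting $\sigma\uparrow s$, we find $u\ge s$ on the open set $\{|x'|^2<Lt,\ |x|<r_0,\ t<r_0^2/(4L)\}$.
Since $s$ is not a local minimum value, $u>s$ there.
\end{proof}

\section{Regularity of mean curvature flow with obstacles}
\begin{theorem}\label{main}
Let $d\ge2$, and assume that $U_0$ and $O_\pm$ satisfy the assumptions in Section 2.
For a.e.\ $s\in(-s_0,s_0)$, let $U_t$, $M_t$ be the level set solution with initial data $U_0^s$ and obstacles $O^s_\pm$.
Then there are Radon measures $\{\mu_t\}_{t\ge0}$, a relatively closed set $\mathcal S\subset M=\{(x,t):t>0,\ x\in M_t\}$,
and a set $\mathcal C\subset\mathcal S$ such that the following hold.
\begin{enumerate}
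\item $\mu_0=\Ha^{d-1}\lfloor_{\partial U^s_0}$, and $\{\mu_t\}$ is a Brakke flow off $\overline{O^s_+\cup O^s_-}$.
\item $M\setminus\mathcal S$ is locally a single graph of class $W^{2,1}_\infty$ and satisfies \eqref{law}.
It is smooth away from the obstacles.
\item $\Pa^{d-1}(\mathcal S\cap\{t\le T\})<\infty$ for every $T>0$.
\item $\Pa^{d-1}(\mathcal S\setminus\mathcal C)=0$. Every point of $\mathcal C$ lies on the boundary of an obstacle.
Its tangent flow is the tangent hyperplane of the obstacle with multiplicity two for $t<0$, and is zero for $t>0$.
\item $\mu_t=\Ha^{d-1}\lfloor_{M_t}=\|\nabla\chi_{U_t}\|$ for all but countably many $t$.
\item If $d\ge3$, then $\Ha^{d-3}(\{x:(x,t)\in\mathcal S\})=0$ for a.e.\ $t$.
If $d=2$, the set of singular times is $\Ha^{1/2}$-null.
In particular, for $d=2,3$ and a.e.\ $t$, the set $M_t$ is empty or a closed embedded $C^{1,1}$ hypersurface.
\item For every $\phi\in C^1_c(\Omega\times(0,\infty))$,
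\begin{equation}\label{energy}
\int_0^\infty\!\!\int_\Omega\{(\nabla\phi-\phi h)\cdot v+\phi_t\}\,d\mu_tdt=2\int_{\mathcal C}\phi\,d\Pa^{d-1},
\end{equation}
where $v$ is given by \eqref{law}.
\end{enumerate}
\end{theorem}

\begin{remark}\label{sharp}
The conclusions (2) and (3) are sharp.
For small $a>0$ take $O_+=B_a$, $O_-=\emptyset$, and $U_0=B_{2a}\cup(B_{4a}\setminus\overline{B_{3a}})$.
The innermost sphere shrinks until it reaches the obstacle and then stops, so the velocity is discontinuous.
The middle sphere reaches the obstacle at a later time $t_*$.
Thus $\partial O^s_+\times\{t_*\}\subset\mathcal C$ for every small $s$,
and both $\Pa^{d-1}(\mathcal S)$ and the right-hand side of \eqref{energy} can be positive.
\end{remark}

\begin{remark}
The theorem says nothing about the exceptional values of $s$, and the obstacles move with $s$, as in \cite{lt}.
Away from the obstacles we prove that $\mathcal S$ is $\Pa^{d-1}$-null; the expected dimension there is $d-2$.
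By (5) the level set solution does not fatten.
We do not study the multiplicity of the Allen-Cahn limit in \cite{takasao}.
\end{remark}

\begin{proof}
We take $s$, $\mu_t$, $\mathcal S$, and $\mathcal C$ as in Section 5, where (1) was proved.

First we prove (2). Near a point of $M\setminus\mathcal S$ the flow is the graph of a function $f\in W^{2,1}_p$.
It moves with velocity $(H-\bar g)\nu$, where $\bar g$ is the weak limit of $g$ and $\nu$ points into $U_t$.
We have $|\bar g|\le K$, $\bar g=0$ off $\partial O^s_+\cup\partial O^s_-$, and $\pm\bar g\ge0$ on $\partial O^s_\pm$.
On the contact set $f_t=0$ almost everywhere. This gives \eqref{law}, and the smoothness away from the obstacles.

The $W^{2,1}_\infty$ bound follows by the usual argument for obstacle problems.
Let $f_0\in C^{1,1}$ describe the obstacle, with $f\ge f_0$.
Then $f-f_0$ solves a linear uniformly parabolic equation with continuous coefficients and bounded right-hand side.
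We claim that $f-f_0\le Cr^2$ on $P_r(Y)$, locally uniformly for contact points $Y$.
Otherwise choose $Y$ and $r$ that almost maximize $r^{-2}\sup_{P_r(Y)}(f-f_0)$ among radii bounded below, and rescale.
In the limit we get a non-negative, nonzero entire solution of a constant coefficient equation,
which vanishes at the origin and grows at most quadratically.
This contradicts the strong maximum principle and forward uniqueness.
So, at distance $r$ from the contact set, $f$ differs from an affine function by $O(r^2)$ in a cylinder of radius $r/2$.
Interior estimates then bound $f_t$ and $\nabla^2f$.

Next we prove (3) and (4). Let $X\in\mathcal S$ lie off the obstacles.
Outside a $\Pa^n$-null set, (B) gives a tangent flow which is a cone with a junction or a hyperplane of multiplicity $Q\ge2$.
In the latter case $j\le1$ for one of the two signs. In both cases $X\in\mathcal N$ by Lemma~\ref{null}.
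Now let $X\in\mathcal S$ lie on $\partial O^s_+$. By Lemma~\ref{contact}, $Q=\Theta(X)\ge2$ and $\mathcal D(X,\kappa_0)>c_0$.
If $Q>j$, then $X\in\mathcal N$. Otherwise $Q=j=2$, so $X\in\mathcal C$.
The same holds on $\partial O^s_-$.
Thus Lemma~\ref{cover} gives (3) and $\Pa^n(\mathcal S\setminus\mathcal C)=0$.
The description of the tangent flow follows from Lemmas~\ref{contact} and \ref{clean}.

By (3), the time slice of $\mathcal S$ is $\Ha^n$-null for all but countably many $t$.
It is then also $\mu_t$-null, by the area ratio bound.
At the other points of $M_t$, the surface has multiplicity one and separates $\{u>s\}$ from $\{u<s\}$. This proves (5).

To prove (6), apply Lemma~\ref{clean} and Egorov's theorem.
Up to a $\Pa^n$-null set, $\mathcal S$ is a countable disjoint union of compact sets $\mathcal C_l\subset\mathcal C$ such that
\begin{equation}\label{flat}
|t-t'|\le\varpi_l(|x-x'|)\,|x-x'|^2\qquad\text{for }(x,t),(x',t')\in\mathcal C_l,
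\end{equation}
where $\varpi_l\le1$ is nondecreasing and $\varpi_l(0+)=0$.
Cover $\mathcal C_l$ by subsets of diameters $\delta_j\le\delta$ with $\sum\delta_j^n\le C$.
Their projections to the time axis lie in intervals of length $\varpi_l(\delta)\delta_j^2$.
Let $\delta\to0$. If $n\ge2$, Fatou's lemma shows that almost every time slice of $\mathcal C_l$ is $\Ha^{n-2}$-null.
If $n=1$, the projection of $\mathcal C_l$ is $\Ha^{1/2}$-null.
For the remaining null set we use the same argument, with lengths $\delta_j^2$ and $\sum\delta_j^n\to0$.

Finally we prove (7). The smooth flows satisfy
\[
\int\{\Phi_t+S\,\partial_\nu\Phi-\Phi HS\}\,d\pi^s=0,\qquad\Phi=\phi(x,t)\vartheta(z).
\]
The term containing $\vartheta'$ tends to zero, since $\nu_z\to0$ in $L^2_{loc}(\pi^s)$.
By \eqref{diss}, a subsequence gives
\begin{equation}\label{lim}
\iint(\phi_t+\nabla\phi\cdot v)\,d\mu_tdt=\int\phi\,d\mathfrak d,
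\end{equation}
with $v\in L^2_{loc}(d\mu_tdt)$ and a signed measure $\mathfrak d$ on $M$ such that $|\mathfrak d|(P_r)\le Cr^n$ for small $r$.
On $M\setminus\mathcal S$ the graphs converge in $C^1$ in space and weakly in $W^{2,1}_p$.
So there $v$ is the normal velocity, and $d\mathfrak d=h\cdot v\,d\mu_tdt=|v|^2d\mu_tdt$.
By (5), $\mathcal S$ is null for $d\mu_tdt$.
The growth bound, (3), and (4) therefore give
\[
d\mathfrak d=|v|^2\,d\mu_tdt+\theta\,d\Pa^n\lfloor_{\mathcal C}
\]
with a locally bounded function $\theta$. It remains to show that $\theta=2$.

The standard density theorems show that, at $\Pa^n$-a.e.\ $X\in\mathcal C_l$,
the measures $|v|^2d\mu_tdt$ and $\Pa^n\lfloor_{\mathcal C\setminus\mathcal C_l}$ give mass $o(r^n)$ to $P_r(X)$.
By \eqref{flat}, the projection $(x,t)\mapsto x$ is an isometry from $\mathcal C_l$ into $\partial O^s_+\cup\partial O^s_-$.
Lebesgue's differentiation theorem on this hypersurface and \eqref{flat} show that, at a.e.\ $X$,
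the rescalings of $\theta\,\Pa^n\lfloor_{\mathcal C}$ converge to $\theta(X)\Ha^n\lfloor_{\Pi\times\{0\}}$.
Test \eqref{lim} with $r^{-n}\phi((x-x_0)/r,(t-t_0)/r^2)$, and let $r\to0$.
The term with $v$ vanishes by the Cauchy-Schwarz inequality. By (4) we obtain
\[
2\int_{-\infty}^0\!\int_\Pi\phi_t\,d\Ha^ndt=\theta(X)\int_\Pi\phi(\cdot,0)\,d\Ha^n .
\]
Hence $\theta(X)=2$, and \eqref{energy} follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{aa} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976), 83--97.
\bibitem{acn} L. Almeida, A. Chambolle, and M. Novaga, \emph{Mean curvature flow with obstacles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 667--681.
\bibitem{andrews} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.
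\bibitem{alm} B. Andrews, M. Langford, and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 23--32.
\bibitem{bk} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{brakke} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{brendle} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015), 217--237.
\bibitem{cgg} Y.-G. Chen, Y. Giga, and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991), 749--786.
\bibitem{cms} O. Chodosh, C. Mantoulidis, and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.
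\bibitem{cm} T.~H. Colding and W.~P. Minicozzi II, \emph{Level set method; partial regularity in $\R^3$}, arXiv:2611.18988.
\bibitem{ecker} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem{es1} L.~C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991), 635--681.
\bibitem{es4} L.~C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature IV}, J. Geom. Anal. 5 (1995), 77--114.
\bibitem{fros} A. Figalli, X. Ros-Oton, and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.
\bibitem{huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem{ilmanen} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.
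\bibitem{ikk} K. Ishii, H. Kamata, and S. Koike, \emph{Remarks on viscosity solutions for mean curvature flow with obstacles}, Springer Proc. Math. Stat. 215 (2017), 83--103.
\bibitem{kt} K. Kasai and Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014), 1--68.
\bibitem{lt} T. Laux and K. Takasao, \emph{Generic mean curvature flow with obstacles}, arXiv:2507.06150.
\bibitem{mercier} G. Mercier, \emph{Mean curvature flow with obstacles: a viscosity approach}, preprint, 2014.
\bibitem{mn} G. Mercier and M. Novaga, \emph{Mean curvature flow with obstacles: existence, uniqueness and regularity of solutions}, Interfaces Free Bound. 17 (2015), 399--426.
\bibitem{nt} K. Nik and K. Takasao, \emph{On an obstacle problem for the Brakke flow with a generalized right-angle boundary condition}, arXiv:2404.03763.
\bibitem{st} S. Stuvard and Y. Tonegawa, \emph{End-time regularity theorem for Brakke flows}, Math. Ann. 390 (2024), 3317--3353.
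\bibitem{takasao} K. Takasao, \emph{On obstacle problem for Brakke's mean curvature flow}, arXiv:2102.06375.
\bibitem{white97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.
\bibitem{white00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.
\bibitem{white05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.
\end{thebibliography}
\end{document}
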